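# The worst-case convergence exponent of fictitious play

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that fictitious play converges at rate $O(t^{-1/\min(m,n)})$ in every $m\times n$ zero-sum game, under any tie-breaking. This improves the Robinson–Shapiro bound $O(t^{-1/(m+n-2)})$ and matches the lower bound of Daskalakis and Pan. We also construct $n\times n$ games in which no tie occurs after the first move and the rate is $\Theta(t^{-1/\lceil n/7\rceil})$. This answers a question of Abernethy, Lazarsfeld and Wibisono, who obtained $t^{-\Theta(1/\sqrt n)}$. Both proofs treat learning as a discretized Hamiltonian system.

## 1. Background and results

Let $A\in\mathbb R^{m\times n}$. In fictitious play [6], each player repeatedly plays a best response to the opponent's empirical strategy. If $\bar x_t,\bar y_t$ are the empirical strategies after $t$ steps, the error is
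$$\mathrm{Gap}(t)=\max_i(A\bar y_t)_i-\min_j(A^\top\bar x_t)_j .$$

**Known upper bounds.** Robinson [13] proved convergence, and Shapiro [14] extracted the rate $O(t^{-1/(m+n-2)})$ in 1958. This has remained the best general bound (see [2]). Karlin [10] conjectured $O(t^{-1/2})$. That rate holds for positive diagonal matrices with lexicographic tie-breaking [1], and for symmetric play in generalized rock-paper-scissors [11].

**Known lower bounds.** Daskalakis and Pan [8] proved that, for each $n\ge2$, some execution on the $n\times n$ identity matrix has $\mathrm{Gap}(t)=\Theta(t^{-1/n})$ for infinitely many $t$. Their execution breaks ties adversarially.

With no ties after the first move, Wang [15] obtained $\Omega(t^{-1/3})$. Abernethy, Lazarsfeld and Wibisono [2] then obtained $\Theta(t^{-1/k})$ with $(k+1)^2-5$ actions, or $(k+1)^2-9$ in a variant. They ask whether $n\times n$ games can have rate $t^{-\Theta(1/n)}$ under fixed tie-breaking.

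**New results.** Let $\Pi_n$ be the orthogonal projection onto the sum-zero vectors of $\mathbb R^n$, and put
$$r(A)=\operatorname{rank}(\Pi_mA\Pi_n)\le\min\{m-1,\ n-1,\ \operatorname{rank}A\}.$$

> **Theorem 1.** For every $A$ there is a constant $C_A$ such that every execution of fictitious play satisfies, for all $t\ge1$,
> $$\mathrm{Gap}(t)\le C_A\,t^{-1/(r(A)+1)}\le C_A\,t^{-1/\min(m,n)}.$$

By [8], applied to identity matrices with duplicated rows or columns, the exponent is optimal for all $m,n\ge2$ and for every value $r\ge1$. Theorem 1 also proves Karlin's conjecture for all $2\times n$ games.

> **Theorem 2.** For every $k\ge3$ there is a rational skew-symmetric game with $7k-6$ actions and the following property. If both players start with action 1, then every later best response is unique and $\mathrm{Gap}(t)=\Theta(t^{-1/k})$. Consequently, for every $n\ge15$ there is such an $n\times n$ game with $\mathrm{Gap}(t)=\Theta(t^{-1/\lceil n/7\rceil})$.

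So, for $n\ge 15$, the worst-case exponent without ties lies between $1/n$ and $7/n$.

The upper bound holds in greater generality. A *network zero-sum game* is a skew-symmetric block matrix $\mathcal A=(A^{(ij)})$ with zero diagonal blocks. A mixed profile $x_t$ updates the cumulative payoffs by $y_{t+1}=y_t+\mathcal Ax_t$, from an arbitrary $y_0$. The *slack* of an action is the amount by which its cumulative payoff trails that of its owner's best action. Let $2r$ be the rank of the skew form $\mathcal A$ on the vectors that sum to zero in each player's block. For two players, $r=r(A)$.

> **Theorem 3.** Suppose that, at every step, each player's mixed strategy has mean squared slack at most a fixed constant. Then the sum of the players' regrets after $t$ steps is $O(t^{r/(r+1)})$.

The hypothesis covers the following rules.

- Simultaneous and alternating fictitious play. The slack of the chosen action is zero or bounded, respectively.
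- Multiplicative weights with any fixed step size $\eta$. An action with slack $s$ has probability at most $e^{-\eta s}$.
- Follow-the-regularized-leader with any fixed step size and a Lipschitz regularizer, such as the Euclidean one. Shifting mass to a best action shows that the slack is bounded on the support.

Earlier $O(\sqrt t)$ bounds for fixed-step gradient descent treat $2\times2$ games [5] and rock-paper-scissors games [11]. Robinson's rate was extended to boundedly perturbed fictitious play in [7].

**Method.** Bailey and Piliouras [4] showed that continuous-time learning in network zero-sum games is Hamiltonian. The energy is a convex function of the cumulative payoffs, and the discrete algorithm is Euler's method, which adds energy. Related formulations appear in [9, 12, 3, 1].

In this picture, $t\cdot\mathrm{Gap}(t)$ is the energy error and $r$ is the number of degrees of freedom. Robinson's induction loses in the exponent once per action. We show that it need only lose once per degree of freedom.

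## 2. Reduction to an energy estimate

Let $M$ be an $N\times N$ skew-symmetric matrix, and let $\Delta$ be the probability simplex in $\mathbb R^N$. The *energy* of a score vector $z\in\mathbb R^N$ is $H(z)=\max_i z(i)$. Along a sequence $(z_t)$, write $H_t=H(z_t)$ and $s_t(i)=H_t-z_t(i)$.

A **$\delta$-path** is a sequence with arbitrary $z_0$ such that
$$z_{t+1}=z_t+Mx_t,\qquad x_t\in\Delta,\qquad \sum_i x_t(i)\,s_t(i)^2\le\delta^2 .$$

We say that $M$ **has exponent $\alpha\ge0$** if, for each $\delta$, there is a constant $C$ such that every $\delta$-path of length $T\ge1$ satisfies $|H_T-H_0|\le CT^\alpha$. The constant must not depend on $z_0$.

> **Theorem 4.** If the skew form $M$ has rank $2r$ on the sum-zero hyperplane, then $M$ has exponent $r/(r+1)$.

*Proof of Theorems 1 and 3 from Theorem 4.* Let $P$ be the matrix whose columns are the 0/1 vectors of the pure profiles. Put $M=P^\top\mathcal AP$ and $z_t=P^\top y_t$. If $\xi_t$ is the product distribution of the players' strategies, then $P\xi_t=x_t$, so $z_{t+1}=z_t+M\xi_t$.

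The slack of a profile is the sum of the slacks of its actions. By Minkowski's inequality, $(z_t)$ is a $\delta$-path for a fixed $\delta$. The map $P$ sends the sum-zero hyperplane onto the product of the players' sum-zero spaces, so $M$ has rank $2r$ on that hyperplane.

The realized payoffs sum to zero. Hence $H_t$ is the sum of the regrets, up to an error bounded in terms of $y_0$. For two players with $y_0=0$, it equals $t\cdot\mathrm{Gap}(t)$. ∎

## 3. Proof of Theorem 4

Rescale so that $|M_{ij}|\le1$. One step then changes $H$ by at most 1 and each slack by at most 2. Constants in this section may depend on $M$, $\delta$ and the exponent under discussion, but not on the path.

Write $M_S$ for the principal submatrix on a nonempty set $S$. A **rest point** of $M$ is a vector $x\in\Delta$ with $Mx=0$. For a rest point, skew-symmetry shows that $\langle x,z_t\rangle$ is conserved.

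**Lemma 5 (localization).** Let $L\ge1$. Consider a $\delta$-path of length $\ell\le L$, and let $S=\{i:s_0(i)\le3L\}$. If $M_S$ has exponent $\alpha$, then $|H_\ell-H_0|=O(L^\alpha)$.

*Proof.* Actions outside $S$ have slack greater than $L$ throughout the path. So the maximum is always attained in $S$. The mean slack is at most $\delta$, so $x_t$ puts mass at most $\delta/L$ outside $S$.

Move this mass to a maximizer of $z_t$, obtaining $x'_t$. Define $z'_0=z_0|_S$ and $z'_{t+1}=z'_t+M_Sx'_t$. Then $\|z'_t-z_t|_S\|_\infty\le2\delta$, so corresponding slacks differ by at most $4\delta$.

Moving the mass did not increase the mean of $s_t^2$. Hence $(z'_t)$ is a $5\delta$-path for $M_S$. Its energy change is within $2\delta$ of $H_\ell-H_0$. ∎

The next lemma shows that, in the absence of a rest point, adding an action costs nothing in the exponent.

**Lemma 6 (drift).** Let $\alpha>0$. Suppose that $M$ has no rest point and that every proper principal submatrix has exponent $\alpha$. Then $M$ has exponent $\alpha$.

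*Proof.* If $Mx=\lambda\mathbf 1$ with $x\in\Delta$, then $\lambda=x^\top Mx=0$. So the compact convex set $M\Delta$ is disjoint from the line $\mathbb R\mathbf 1$. Separation gives $u$ and $c>0$ with
$$\langle u,\mathbf 1\rangle=0,\qquad\|u\|_1=1,\qquad\langle u,Mx\rangle\ge c\quad(x\in\Delta).$$

Thus $\phi_t=\langle u,z_t\rangle=-\langle u,s_t\rangle$ increases by at least $c$ per step. Let $t_0$ minimize $|\phi_t|$ over $0\le t\le T$. Then
$$\max_i s_t(i)\ge|\phi_t|\ge\tfrac12|\phi_t-\phi_{t_0}|\ge\tfrac c2|t-t_0|.\tag{1}$$

For each $j\ge0$ with $c2^j\ge7$, the steps with $2^j\le|t-t_0|<2^{j+1}$ form at most two intervals. Cut them into $O(1/c)$ blocks of length at most $L=\lfloor c2^j/7\rfloor$.

By (1), some action has slack greater than $3L$ at the start of each block. Lemma 5 therefore applies with a proper subset $S$, and the block changes the energy by $O(2^{j\alpha})$.

Only $O(1/c)$ steps lie in no block. Summing over $2^j\le T$ gives $O(T^\alpha)$. ∎

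**Lemma 7 (rank).** If $\operatorname{rank}M_S=\operatorname{rank}M$, then every rest point of $M_S$, extended by zeros, is a rest point of $M$. Otherwise, $\operatorname{rank}M_S\le\operatorname{rank}M-2$.

*Proof.* Let $M'$ consist of the columns of $M$ indexed by $S$. Then $\ker M'\subseteq\ker M_S$ and $\operatorname{rank}M_S\le\operatorname{rank}M'\le\operatorname{rank}M$. Equality of the ranks forces equality of the kernels. The second claim holds because skew-symmetric matrices have even rank. ∎

**Lemma 8.** Let $\alpha>0$, and suppose that every skew-symmetric matrix of rank at most $2r$ has exponent $\alpha$. Then so does every skew-symmetric matrix of rank $2r+2$ with no rest point.

*Proof.* Induct on the size of the matrix. By Lemma 7, each proper principal submatrix either has rank at most $2r$, or has rank $2r+2$ and no rest point. In both cases it has exponent $\alpha$. Apply Lemma 6. ∎

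For $\alpha=0$, the sum in Lemma 6 would lose a logarithm. We treat this case separately.

**Lemma 9.** If $M$ has rank 2 and no rest point, then it has exponent 0.

*Proof.* The zero matrix has exponent $1/2$, so $M$ has exponent $1/2$ by Lemma 8.

Write $M_{ij}=\det(a_i,a_j)$ with $a_i\in\mathbb R^2$. Since there is no rest point, the convex hull of the $a_i$ misses the origin. After a rotation, $a_i=\lambda_i(\theta_i,1)$ with $\lambda_i>0$. Thus $M_{ij}=\lambda_i\lambda_j(\theta_i-\theta_j)$.

Fix $i,j$ with $M_{ij}>0$. The quantity
$$\frac{z_t(i)}{\lambda_i}-\frac{z_t(j)}{\lambda_j}
=H_t\Big(\frac1{\lambda_i}-\frac1{\lambda_j}\Big)-\frac{s_t(i)}{\lambda_i}+\frac{s_t(j)}{\lambda_j}$$
increases at each step by $(\theta_i-\theta_j)\langle\lambda,x_t\rangle$, which is at least a constant $c>0$.

Put $w^{ij}_t=w^{ji}_t=1+s_t(i)+s_t(j)$, and let $t_0$ minimize it over the path. Comparing the times $t$ and $t_0$ gives
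$$c|t-t_0|\le C|t-t_0|^{1/2}+Cw^{ij}_t .$$
Hence $w^{ij}_t\ge c'(1+|t-t_0|)$ for some $c'>0$, and so $\sum_t(w^{ij}_t)^{-2}=O(1)$.

The increment $H_{t+1}-H_t$ lies between $(Mx_t)_i$ and $(Mx_t)_{i'}$, where $i$ maximizes $z_t$ and $i'$ maximizes $z_{t+1}$. Both actions have slack at most 2 at time $t$. For any action $i$ with $s_t(i)\le 2$,
$$|(Mx_t)_i|\le\sum_{j:M_{ij}\ne0}x_t(j)
\le\sum_{j:M_{ij}\ne0}\min\Big\{1,\frac{\delta^2}{s_t(j)^2}\Big\}
\le C\sum_{j:M_{ij}\ne0}(w^{ij}_t)^{-2},$$
where the minimum is read as 1 if $s_t(j)=0$. Summing over $t$ proves the lemma. ∎

The last ingredient is a form of Robinson's block argument [13].

**Lemma 10.** Let $0\le\alpha<1$. Suppose that $M_S$ has exponent $\alpha$ whenever no rest point of $M$ is supported in $S$. Then $M$ has exponent $1/(2-\alpha)$.

*Proof.* Put $L=\lceil T^{1/(2-\alpha)}\rceil$, and cut the path into at most $T/L+1$ blocks of length at most $L$. Call the block starting at time $a$ *anchored* if some rest point of $M$ is supported in $\{i:s_a(i)\le3L\}$. For such a rest point $x$ and any time $b$, conservation gives
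$$H_a\le\langle x,z_a\rangle+3L=\langle x,z_b\rangle+3L\le H_b+3L .$$

If anchored blocks exist, the energies at the starts of the first and last of them therefore differ by at most $3L$. The last anchored block itself changes the energy by at most $L$.

Every block outside this stretch is unanchored and contributes $O(L^\alpha)$, by Lemma 5. The total is $O(L+TL^{\alpha-1})=O(L)$. ∎

*Proof of Theorem 4.* We prove two statements by induction on $r$.

- $(\mathrm A_r)$: Every $M$ of rank at most $2r$ has exponent $r/(r+1)$.
- $(\mathrm B_r)$: Every $M$ of rank $2r+2$ with no rest point has exponent $r/(r+1)$.

Statement $(\mathrm A_0)$ is trivial, and $(\mathrm B_0)$ is Lemma 9. Assume $(\mathrm A_r)$ and $(\mathrm B_r)$, and let $M$ have rank $2r+2$.

If $S$ supports no rest point of $M$, Lemma 7 shows that $(\mathrm A_r)$ or $(\mathrm B_r)$ applies to $M_S$. By Lemma 10, $M$ has exponent
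$$\frac1{2-r/(r+1)}=\frac{r+1}{r+2}.$$
This proves $(\mathrm A_{r+1})$, and Lemma 8 gives $(\mathrm B_{r+1})$.

Finally, let $M$ have rank $2r$ on the sum-zero hyperplane. If $M$ has a rest point, that kernel vector complements the hyperplane, so $\operatorname{rank}M=2r$. If it has none, its rank is $2r$ or $2r+2$. In every case $(\mathrm A_r)$ or $(\mathrm B_r)$ applies. ∎

## 4. Proof of Theorem 2

A **strict run** of a skew-symmetric matrix $M$ is a sequence $z_{t+1}=z_t+M_{\cdot\,i_t}$ in which each action $i_t$ is the unique maximizer of $z_t$. Its energy is nondecreasing, because $M_{ii}=0$.

We use the idea of nesting slow runs and resetting their scores [8, 15, 2], with reset lengths given by polynomials as in [2]. The construction in [2] produces an infinite trajectory at every level, and level $k$ costs $\Theta(k)$ new actions. We instead nest *finite* runs, at a cost of four actions per level. We then join these runs into an infinite trajectory only once.

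### 4.1 Checking that a schedule is strict

Fix initial scores and a proposed sequence of actions $i_t$. Let $h_t=z_t(i_t)$ be the score of the scheduled action. At the end of a finite schedule, use the score of the last action. Assume that $h_t$ is nondecreasing.

The *deficit* of an action $x$ is $h_t-z_t(x)$. Call step $t$ **safe** for $x$ if $M_{x i_t}\le0$, and **closing** for $x$ if $M_{x i_t}>h_{t+1}-h_t$. Safe steps do not decrease the deficit, and closing steps strictly decrease it. This gives the following criterion.

**Observation 11.** Suppose that the steps in $[t_1,t_2)$ consist of safe steps followed by closing steps. If the deficit is positive at $t_1$ and nonnegative at $t_2$, then it is positive throughout $[t_1,t_2)$.

### 4.2 Finite runs

**Lemma 12.** For each $d\ge0$ there are a rational skew-symmetric matrix $G$ of size $4d+1$ and a rational vector $v$, both with entries in $[-\frac14,\frac14]$, with the following property. For every integer $q\ge1$, $G$ has a strict run with initial scores $z(q)$, action counts $X(q)$ and length $\tau(q)\ge1$ such that:

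1. The initial energy is 0 and the final energy is $e(q)=q+q^2+\dots+q^d$.
2. $GX(q)=b(q)v$ for a positive integer $b(q)$.
3. The functions $z,b,X$ are rational polynomials, with $\deg z\le d$, $\deg b\le d$ and $\deg X\le d+1$.
4. For every $s\le\tau(q)$, the last $s$ steps gain at most $s/q$ energy.

Property 2 and skew-symmetry imply
$$\langle v,X(q)\rangle=0.\tag{2}$$

*Proof.* For $d=0$, play a single action once, with $G=v=z=e=0$ and $b=1$.

Given level $d$, put $g=e+1$ and add four actions $B,D,R,U$. Assign each action a vector $(\lambda,\mu)$ in a new phase plane:
$$B:(-1,0),\qquad D:(1,-1),\qquad\text{old actions}:(1,0),\qquad R:(1,1),\qquad U:(1,2).$$
The payoff of $x$ against $x'$ is $\mu_x\lambda_{x'}-\lambda_x\mu_{x'}$, plus the terms in $G$ and $v$ shown here:

| | $B$ | $D$ | old $i'$ | $R$ | $U$ |
|---|---|---|---|---|---|
| $B$ | $0$ | $-1$ | $0$ | $1$ | $2$ |
| $D$ | $1$ | $0$ | $-1$ | $-2$ | $-3$ |
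| old $i$ | $0$ | $1$ | $G_{ii'}$ | $-1-v_i$ | $-2$ |
| $R$ | $-1$ | $2$ | $1+v_{i'}$ | $0$ | $-1$ |
| $U$ | $-2$ | $3$ | $2$ | $1$ | $0$ |

In the same order, the initial scores are
$$0,\qquad \tfrac15-b-g,\qquad z_i+\tfrac25-b-g,\qquad-\tfrac25-\tau-b,\qquad-\tfrac15-2\tau-2b .$$
All but the first are negative.

Let the *position* $(\theta,y)$ be the sum of the vectors played so far. The score of $x$ is its initial score, plus $\mu_x\theta-\lambda_xy$, plus the accumulated terms in $G$ and $v$.

For $j=0,\dots,12q-1$, play the following cycle, where $a_j=b+(2j+1)g$. It starts at position $(0,jg)$.

| Play | Length | Final position | Score of the action played |
|---|---|---|---|
| $B$ | $a_j$ | $(-a_j,\ jg)$ | $jg$ |
| $D$ | $a_j$ | $(0,\ -b-(j+1)g)$ | $jg+\frac15$ |
| old run | $\tau$ | $(\tau,\ -b-(j+1)g)$ | $jg+\frac25+{}$its score in the old run |
| $R$ | $b$ | $(\tau+b,\ -(j+1)g)$ | $jg+e+\frac35$ |
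| $U$ | $(j+1)g$ | $(\tau+b+(j+1)g,\ (j+1)g)$ | $jg+e+\frac45$ |
| $B$ | $\tau+b+(j+1)g$ | $(0,\ (j+1)g)$ | $(j+1)g$ |

The terms in $G$ and $v$ cancel in each cycle. For the old actions they total $GX-bv=0$, and for $R$ they total $\langle v,X\rangle=0$. The last column then follows by substitution.

Over the whole schedule, the score of $x$ changes by $-12qg\lambda_x$. So $B$ is the unique leader at the beginning and at the end.

During each old run, the old actions have their original scores plus a common constant. Comparisons among them are therefore unchanged. At every step of the schedule,
$$0\le h_{t+1}-h_t\le\tfrac14+\tfrac15<\tfrac34 .$$

Read any row of the payoff table cyclically, starting just after the diagonal. Its entries are first nonpositive and then at least $\frac34$. So Observation 11 applies to each action between successive occurrences of its part of the cycle. It also applies before the first occurrence and after the last. The schedule is a strict run.

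Now divide the matrix and the scores by 12. The entries lie in $[-\frac14,\frac14]$, and the gain is $qg=q+\dots+q^{d+1}$. Property 2 holds with $b_{\rm new}=4qg$ and $v_{\rm new}=-\lambda/4$. Property 3 follows from the initial scores and from summing the lengths over $j$.

For property 4, suppose that the gain in the last $s$ steps lies in $((l-1)g/12,\ lg/12]$ for an integer $l\ge1$. These steps contain the final $B$-stretch of each of the last $l$ cycles. Those stretches have average length at least $6qg$. So $s\ge6qgl$, and the gain is at most $s/q$. ∎

### 4.3 Joining the finite runs

Fix $d\ge1$ and the data of Lemma 12. We call the actions of $G$ *inner* and index them by $a$. Add $p=3(d+2)$ *outer* actions $1,\dots,p$, split into consecutive groups $I_1,I_2,I_3$ of equal size. The new matrix has the form
$$M=\begin{pmatrix}\Lambda G&C\\-C^\top&W\end{pmatrix}.$$

Round $\nu$ will play outer action $i$ for $T_i(\nu)$ steps, for $i=1,\dots,p$ in order. It will then play the inner run with parameter $q=K\nu$. The positive integers $K$ and $\Lambda$ are chosen below.

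Let $V$ be the space of rational polynomials in $\nu$ of degree at most $d+1$, and let $\sigma$ be the shift $\nu\mapsto\nu+1$. After substituting $q=K\nu$, we regard $e,b,\tau,z_a,X_a$ as elements of $V$. From now on put $g=\Lambda e+1$. For skew-symmetric $W$, define
$$\mathcal L_W(T)_i=\sum_{j<i}W_{ij}\,\sigma T_j+\sum_{j>i}W_{ij}\,T_j .$$

We require
$$C\,\sigma T=g\mathbf 1+\Lambda\big((\sigma-1)z-GX\big),\tag{3}$$
$$\mathcal L_W(T)=g\mathbf 1+C^\top X.\tag{4}$$
Equation (3) prepares the inner scores for the next run, with their common offset raised by $g$. Equation (4) says that each outer action gains exactly $g$ between its turns.

**Lemma 13.** There are $K$, $\Lambda>p$, $T\in V^p$ and rational $C,W$, with $W$ skew-symmetric, that satisfy (3), (4) and the following conditions.

- (i) Each $T_i$ has degree $d+1$ and positive leading coefficient, and takes integer values at positive integers.
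- (ii) $W_{ij}=1/\Lambda$ if $i>j$ lie in the same group. Also, $W_{ij}\ge\frac12$ on $I_2\times I_1$, $I_3\times I_2$ and $I_1\times I_3$.
- (iii) $C_{ai}\le-1$ for $i\in I_1$, and $C_{ap}\ge1$. All other entries of $C$ are zero.

*Proof.* **Step 1: a compatibility relation.** On $V\otimes V$, let $S=1\otimes\sigma$, and let $*$ exchange the two factors. Write $\equiv$ for congruence modulo the subspace $\{SY-Y^*:Y\in V\otimes V\}$. For $x,y\in V$,
$$x\otimes\sigma y\equiv y\otimes x,\qquad\text{and hence}\qquad\sigma x\otimes\sigma y\equiv x\otimes y.\tag{5}$$
For every skew-symmetric $W$ of any size and every $T$,
$$\sum_iT_i\otimes\mathcal L_W(T)_i=\sum_{j<i}W_{ij}\,(T_i\otimes\sigma T_j-T_j\otimes T_i)\equiv0.\tag{6}$$
We will choose the durations so that the right side of (4) satisfies the same relation.

**Step 2: the choice of $K$.** Temporarily treat $K$ as an indeterminate, with $\sigma$ acting on $\mathbb Q[q,K]$ by $q\mapsto q+K$. The operators $\nabla_\pm=(\sigma^{\pm1}-1)/K$ preserve this ring.

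For $0\le j\le d$, the polynomial $\nabla_+^je$ has degree $d-j$ in $q$. Its leading coefficient is a nonzero rational number independent of $K$. We can therefore write
$$z_a=\sum_{j=0}^dc_{aj}(K)\,\nabla_+^je,\qquad c_{aj}\in\mathbb Q[K].$$
Put
$$\Psi(q,K)=\sum_{a,j}c_{aj}(K)\,\nabla_-^{j+1}X_a\in\mathbb Q[q,K].$$

Now fix $K$ to be a common denominator of the coefficients of $\Psi$. Then $f(\nu)=K\Psi(K\nu,K)$ lies in $V$, has integer coefficients, and does not depend on $\Lambda$.

We have $\Lambda(\sigma-1)z_a=K\sum_jc_{aj}\nabla_+^{j+1}g$. By (5), $x\otimes\nabla_+y\equiv\nabla_-x\otimes y$. Therefore
$$\Lambda\sum_aX_a\otimes(\sigma-1)z_a\equiv f\otimes g.\tag{7}$$

**Step 3: the durations.** Define
$$P_1(\nu)=\sum_{j=0}^{\nu-1}\big(2g(j)+g(j-1)\big),\qquad P_2=P_1+\sigma^{-1}g,\qquad P_3=P_2+g .$$
These integer-valued polynomials satisfy
$$P_3-P_2=g,\qquad\sigma P_1-P_3=g,\qquad\sigma P_2-\sigma P_1=g.\tag{8}$$
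The left sides are the entries of $\mathcal L(P)$ for the rock-paper-scissors matrix. So (6) gives
$$(P_1+P_2+P_3)\otimes g\equiv0.\tag{9}$$

Write $P_\beta=\Lambda\bar P_\beta+\tilde P_\beta$, with $\bar P_\beta$ and $\tilde P_\beta$ independent of $\Lambda$. The three $\bar P_\beta$ have degree $d+1$ and the same positive leading coefficient. Since $\bar P_1\neq\bar P_3$, these two are linearly independent.

For each $\beta$, choose a basis $(\bar T_i)_{i\in I_\beta}$ of $V$ whose sum is $\bar P_\beta$ and whose coefficients of $\nu^{d+1}$ are positive. In group 3, also require $\bar T_p=\bar P_1/2$. To do this, extend $\{\bar P_\beta\}$, or $\{\bar P_3,\bar P_1/2\}$, to a basis using polynomials with small positive coefficients of $\nu^{d+1}$. Then subtract all the other basis elements from $\bar P_\beta$.

Let $\Lambda$ be a large multiple of the denominators of all the $\bar T_i$. Set $T_i=\Lambda\bar T_i$, except that the first duration in each group is adjusted so that the three group totals are
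$$P_1,\qquad P_2-\tau-f,\qquad P_3 .$$
In the rest of this proof, $O(\cdot)$ bounds coefficients as $\Lambda\to\infty$. We have $T_i=\Lambda\bar T_i+O(1)$. So, for large $\Lambda$, condition (i) holds and each group of durations is a basis of $V$.

**Step 4: the matrix $C$.** Let $u_i=-1$ on $I_1$, let $u_p=2$, and let $u_i=0$ otherwise. Then $\sum_iu_iT_i=-\tilde P_1=O(1)$.

For a constant $\kappa$, put $C_{ai}=\kappa u_i+C'_{ai}$, with $C'$ supported on the columns $I_1$. Since $(\sigma T_i)_{i\in I_1}$ is a basis, equation (3) determines $C'$.

Dividing (3) by $\Lambda$ shows that $C'$ tends to a limit that is independent of $\kappa$. Fix an integer $\kappa$ that exceeds the absolute values of the entries of this limit by at least 2. Then $C=O(1)$, and (iii) holds for large $\Lambda$.

By (2), $\sum_aX_a\otimes(GX)_a=\langle v,X\rangle\otimes b=0$. Using (9) and (5), and then (3) and (7), we get
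$$\begin{aligned}
\sum_iT_i\otimes\big(g+(C^\top X)_i\big)
&\equiv-(\tau+f)\otimes g+\sum_aX_a\otimes(C\sigma T)_a\\
&\equiv-(\tau+f)\otimes g+\tau\otimes g+f\otimes g=0 .
\end{aligned}\tag{10}$$

**Step 5: the matrix $W$.** Let $W^0$ be the skew-symmetric matrix with the within-group entries prescribed in (ii), and with entries 1 on $I_2\times I_1$, $I_3\times I_2$ and $I_1\times I_3$. By (8), the residual
$$\rho=g\mathbf 1+C^\top X-\mathcal L_{W^0}(T)$$
is $O(1)$.

Put $Z_\beta=\sum_{i\in I_\beta}T_i\otimes\rho_i$, which is $O(\Lambda)$. By (6) and (10),
$$Z_1+Z_2+Z_3=SY-Y^*$$
for some $Y$. Using a fixed rational right inverse of the map $Y\mapsto SY-Y^*$ on its image, we may take $Y=O(\Lambda)$.

We seek a skew-symmetric $W'$ that vanishes within groups and satisfies $\mathcal L_{W'}(T)=\rho$. Each group of durations is a basis, so choosing $W'$ is the same as choosing the three tensors
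$$Y_{\beta\gamma}=\sum_{i\in I_\beta,\ j\in I_\gamma}W'_{ij}\,T_i\otimes T_j\qquad(\beta>\gamma).$$
For the same reason, the required equations are equivalent to
$$Z_1=-(Y_{21}+Y_{31})^*,\qquad Z_2=SY_{21}-Y_{32}^*,\qquad Z_3=S(Y_{31}+Y_{32}).$$
They are solved by
$$Y_{32}=Y+Z_1^*,\qquad Y_{21}=Y-S^{-1}Z_3,\qquad Y_{31}=Y-Y_{21}-Y_{32}.$$

These tensors are $O(\Lambda)$. For each pair of groups, the tensors $\Lambda^{-2}T_i\otimes T_j$ converge to a basis of $V\otimes V$. Hence $W'=O(1/\Lambda)$. For large $\Lambda$, the matrix $W=W^0+W'$ satisfies (4) and (ii). ∎

### 4.4 The infinite schedule is strict

Fix the data of Lemma 13. Choose $\nu_0\ge2\Lambda$ so that all durations are positive for $\nu\ge\nu_0$, and put $E(\nu)=\sum_{j=\nu_0}^{\nu-1}g(j)$.

Choose $0=o_1<o_2<\dots<o_{p+2}=1$ as follows. The increment $o_{i+1}-o_i$ is $1/(2\Lambda)$ when $i$ and $i+1$ lie in the same group. The other four increments are equal, so they lie in $(0,\frac14]$.

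Choose the initial scores so that the following hold in round $\nu=\nu_0$:

- Outer action $i$ has score $E(\nu)+o_i$ during its turn.
- The inner scores at the start of the inner run are $(E(\nu)+o_{p+1})\mathbf 1+\Lambda z(\nu)$.

This is one condition on each coordinate, so it can be arranged. By (3) and (4), both statements then hold in every later round. In particular, $h_t$ is nondecreasing, and comparisons among inner actions are correct during each inner run.

Treat the whole inner run as the turn of every inner action. Each action has positive deficit just after its turn and nonnegative deficit at the start of its next turn. We check the times in between, using (ii) and (iii).

**Inner actions.** The steps of outer actions $1,\dots,p-1$ are safe. The steps of action $p$ are closing.

**Actions in $I_2$.** The later turns in $I_2$, all of $I_3$, and the inner run are safe. All of $I_1$ and the earlier turns in $I_2$ are closing.

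**Actions in $I_3$.** The later turns in $I_3$, the inner run, and all of $I_1$ are safe. All of $I_2$ and the earlier turns in $I_3$ are closing.

Observation 11 settles these three cases.

**Actions in $I_1$.** The earlier turns in $I_1$ are closing. So the deficit is positive during those turns and nonnegative at the end of the preceding inner run.

The action gains at least 1 at each inner step. By property 4 of Lemma 12, its deficit $s\ge1$ steps before the end of the inner run is at least
$$s-\frac{\Lambda s}{K\nu}-\frac14>0 .$$
Before the inner run, the later turns in $I_1$ and all of $I_2$ are safe, and all of $I_3$ is closing. Observation 11 covers this remaining interval.

Thus the schedule is a strict run from the beginning of round $\nu_0+1$.

Round $\nu$ has length $\Theta(\nu^{d+1})$, and $E(\nu)=\Theta(\nu^{d+1})$. It therefore begins at time $\Theta(\nu^{d+2})$. Since the energy is nondecreasing,
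$$H_t=\Theta\big(t^{(d+1)/(d+2)}\big)\qquad(t\to\infty).$$

### 4.5 Starting from zero scores

As in [15, 2], add a setup action. Let $z^\circ$ be the score vector at the beginning of round $\nu_0+1$. Add a common rational constant to make all its entries positive. Give the setup action the column $z^\circ$, and extend the matrix skew-symmetrically.

Playing this action once from zero scores produces $z^\circ$. Its own score is nonpositive from then on, while the energy is positive. So it is never a best response again. Relabel it as action 1.

In a skew-symmetric game, players with equal histories have equal best-response sets. Both players therefore follow the strict run, and
$$\mathrm{Gap}(t)=2H_t/t=\Theta\big(t^{-1/(d+2)}\big).$$
With $d=k-2$, the number of actions is $(4d+1)+3(d+2)+1=7k-6$.

For general $n\ge15$, take $k=\lceil n/7\rceil$ and pad the game with unused copies of the setup action. This proves Theorem 2. ∎

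## 5. What remains open

The constant in Theorem 1 depends on the game through the separation constants in Section 3. Shapiro's constant depends only on the dimensions and the payoff range. We do not prove that the sharp exponent holds with such a uniform constant.

For a skew-symmetric game with $N$ actions in which both players make the same moves, Theorem 4 applies directly with $M=A$. It gives $\mathrm{Gap}(t)=O(t^{-1/\lceil N/2\rceil})$. The fewest actions for which the conclusion of Theorem 2 can hold is therefore between $2k-1$ and $7k-6$. The exact number is open.
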